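\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\op}{\overline\partial}
\newcommand{\ii}{\mathsf i}
\newcommand{\Sym}{\mathrm{Sym}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The fully nonlinear Calder\'on problem in the plane]{The Calder\'on problem for fully nonlinear elliptic equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calder\'on problem, fully nonlinear equation, measurable coefficients, partial data, quasiconformal maps}
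\subjclass[2020]{35R30, 35J60, 30C62, 35J96}

\begin{document}

\begin{abstract}
We prove that every uniformly elliptic equation $F(x,D^2u)=0$ on a smooth bounded simply connected planar domain is determined by its Dirichlet-to-Neumann map on an arbitrary boundary arc. The only ambiguity is the addition to all solutions of one fixed function, which has zero Cauchy data on the arc. The function $F$ is merely measurable in $x$, and it need not be differentiable, convex or homogeneous in the Hessian. Thus all uniformly elliptic Bellman and Isaacs equations without lower order terms are included. The proof uses complex geometrical optics solutions with two real parameters. They satisfy a heat equation in these parameters, and its potential is determined by the measurements. Counting multiple zeros for this heat equation solves the linear problem with bounded measurable coefficients. We then linearize at almost every boundary value and recover the nonlinear equation by a blow-up argument. A local version of the theorem applies to equations of Monge--Amp\`ere type.
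\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the recovery of a fully nonlinear elliptic equation
\begin{equation}\label{eq:general}
F(x,D^2u)=0\quad\text{in }\Omega\subset\R^2
\end{equation}
from boundary measurements of its solutions. We refer to \cite{CC,GT} for the forward theory. The main examples are the following.
\begin{itemize}
\item The linear equation $a^{ij}(x)\p_{ij}u=0$ describes a diffusion without drift.
\item Control of such diffusions, by one player or by two, leads to the Bellman and Isaacs equations
\[
\inf_\beta\sup_\alpha\big(a_{\alpha\beta}^{ij}(x)\p_{ij}u-f_{\alpha\beta}(x)\big)=0.
\]
Pucci's extremal equations are special cases. These operators are in general not differentiable in the Hessian, even when their coefficients are constant.
\item The Monge--Amp\`ere equation $\det D^2u=f(x)$ and other Hessian equations are uniformly elliptic on compact sets of admissible matrices.
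\end{itemize}
The Calder\'on problem for \eqref{eq:general} asks whether the Dirichlet-to-Neumann (DN) map determines the equation.

The usual approach to a nonlinear inverse problem is to differentiate the DN map. First derivatives were used by Isakov \cite{Isa}, and higher derivatives in \cite{KLU,FO,LLLS}. Liimatainen and Lin \cite{LL} applied this approach to a fully nonlinear equation. They recovered a smooth positive source in the planar Monge--Amp\`ere equation from data on the whole boundary, given the second order boundary jet of the source. Lin, Lin and Wang \cite{LLW} treated smooth planar Hessian equations under concavity, homogeneity and nondegeneracy assumptions. Uhlmann and Zimmermann \cite{UZ1} studied $\det D^2u=a(x,u,\nabla u)$ near a background solution, and recovered H\"older sources in the plane. Large boundary values reduce certain source problems to integral geometry in every dimension. This was done for the Monge--Amp\`ere equation by C\^arstea and Ghosh \cite{CG}, for its $L^1$ sources in \cite{UZ2}, and for $k$-Hessian equations in \cite{Lin}. In these works on fully nonlinear equations, the dependence on the Hessian is smooth and is known in advance.

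Here the whole equation is unknown, and uniform ellipticity is the only assumption on its dependence on the Hessian. Higher order linearization is then unavailable. A first linearization need not exist at a given solution, and when it exists its coefficients may be only measurable. The linear results of Imanuvilov, Uhlmann and Yamamoto \cite{IUY10,IUY12} allow data on an arbitrary arc, but require several derivatives of the coefficients. The results of Astala and P\"aiv\"arinta \cite{AP} and of Astala, Lassas and P\"aiv\"arinta \cite{ALP} allow bounded measurable coefficients, but concern symmetric operators in divergence form. We therefore prove the required linear theorem as well.

\subsection{Mathematical formulations and main results}

Throughout the paper, $\Omega\subset\R^2$ is a bounded simply connected domain with $C^\infty$ boundary, and $\Gamma\subset\p\Omega$ is an arbitrary nonempty open set. Let $\Sym$ be the space of real symmetric $2\times2$ matrices. We call $F:\Omega\times\Sym\to\R$ \emph{uniformly elliptic} if it is measurable in $x$, if $F(\cdot,0)\in L^2(\Omega)$, and if there are $0<\lambda_0\leq\lambda_1$ such that
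\begin{equation}\label{eq:elliptic}
\lambda_0\tr M'\leq F(x,M+M')-F(x,M)\leq\lambda_1\tr M'
\end{equation}
for a.e.\ $x$ and all $M,M'\in\Sym$ with $M'\geq0$. By Proposition~\ref{prop:wellposed}, the problem
\begin{equation}\label{eq:dirichlet}
\begin{cases}
F(x,D^2u)=0&\text{a.e.\ in }\Omega,\\
u=\varphi&\text{on }\p\Omega
\end{cases}
\end{equation}
has a unique solution $u_\varphi\in W^{2,2}(\Omega)$ for each real $\varphi\in H^{3/2}(\p\Omega)$. With $\nu$ the Euclidean outer normal, the local DN map is
\[
\Lambda_F^\Gamma:C_c^\infty(\Gamma)\to L^2(\Gamma),\qquad
\Lambda_F^\Gamma(\varphi)=\p_\nu u_\varphi|_\Gamma .
\]

\begin{enumerate}[label=(\textbf{IP})]
\item \textbf{Inverse Problem.} Which pairs of uniformly elliptic equations have the same local DN map?
\end{enumerate}

\begin{remark}\label{rem:gauge}
There are two obstructions to recovering $F$. First, the solutions depend only on the zero sets of the functions $F(x,\cdot)$. Second, let
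\begin{equation}\label{eq:psi}
\psi\in W^{2,2}(\Omega),\qquad \psi|_{\p\Omega}=0,\qquad \p_\nu\psi|_\Gamma=0.
\end{equation}
Replacing $F(x,M)$ by $F(x,M-D^2\psi(x))$ replaces $u_\varphi$ by $u_\varphi+\psi$, and does not change $\Lambda_F^\Gamma$.
\end{remark}

Our main result is that there are no other obstructions.

\begin{theorem}[Unique determination]\label{thm:main}
Let $F_1,F_2$ be uniformly elliptic. Then $\Lambda_{F_1}^\Gamma=\Lambda_{F_2}^\Gamma$ if and only if there is a function $\psi$ satisfying \eqref{eq:psi} such that
\begin{equation}\label{eq:conclusion}
\{M:F_2(x,M)=0\}=\{M:F_1(x,M)=0\}+D^2\psi(x)\quad\text{for a.e.\ }x\in\Omega.
\end{equation}
If in addition $F_1(\cdot,0)=F_2(\cdot,0)=0$, then $\psi=0$.
\end{theorem}

We first prove the linear case.

\begin{theorem}[Linear equations]\label{thm:linear}
Let $a_1,a_2\in L^\infty(\Omega;\Sym)$ be uniformly positive definite. If the equations $a_1^{ij}\p_{ij}v=0$ and $a_2^{ij}\p_{ij}v=0$ have the same local DN map on $\Gamma$, then $a_1=ca_2$ a.e.\ in $\Omega$ for a positive function $c$.
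\end{theorem}

For smooth coefficients with matching first order boundary jets and $\Gamma=\p\Omega$, this is \cite[Theorem 1.4]{LL}.

The next result needs only small perturbations of one boundary value. Fix $\varphi_0\in H^{3/2}(\p\Omega)$, an integer $N\geq2$ and $0<\delta\leq\infty$, and put
\[
B_\delta(\Gamma)=\{\varphi\in C_c^\infty(\Gamma):\|\varphi\|_{C^N(\p\Omega)}<\delta\}.
\]
An \emph{elliptic family} is a map $S:B_\delta(\Gamma)\to W^{2,2}(\Omega;\R)$ with $S(\varphi)|_{\p\Omega}=\varphi_0+\varphi$ for which there is $k<1$ such that all differences $v=S(\varphi)-S(\varphi')$ satisfy
\begin{equation}\label{eq:cone}
|\p\op v|\leq k|\p^2v|\quad\text{a.e.\ in }\Omega.
\end{equation}
Here $\p,\op$ are the complex derivatives. Condition \eqref{eq:cone} says that each difference solves some linear non-divergence equation with a fixed ellipticity ratio.

\begin{theorem}[Local data]\label{thm:local}
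Let $S_1,S_2$ be elliptic families such that $\p_\nu S_1(\varphi)=\p_\nu S_2(\varphi)$ on $\Gamma$ for all $\varphi\in B_\delta(\Gamma)$. Then $S_2(\varphi)-S_1(\varphi)$ is independent of $\varphi$.
\end{theorem}

In source problems, the nonlinearity often forces $\psi=0$. We call a function $G$ of a symmetric matrix \emph{invariant} if it and its domain are invariant under orthogonal conjugation.

\begin{corollary}[Inverse source problems]\label{cor:source}
Consider the equations $G(D^2u)=f_j$ with $f_j\in L^2(\Omega)$, $j=1,2$. Each of the following conditions implies $f_1=f_2$ a.e.\ in $\Omega$.
\begin{enumerate}[label=\rm(\roman*)]
\item The function $G:\Sym\to\R$ is invariant and uniformly elliptic, none of its level sets is a plane, and the two local DN maps agree.
\item The function $G$ is invariant and $C^1$ on an open convex set $\mathcal O\subset\Sym$. The matrix $DG(M)$ is positive definite, and is a multiple of the identity only if $M$ is. For $\varphi\in B_\delta(\Gamma)$, the two equations have solutions $S_j(\varphi)\in W^{2,2}(\Omega)$ with boundary value $\varphi_0+\varphi$, whose Hessians lie in a fixed compact subset of $\mathcal O$ and whose normal derivatives agree on $\Gamma$.
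\end{enumerate}
\end{corollary}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}[label=\rm(\roman*)]
\item Corollary~\ref{cor:source}(i) applies to the nonlinear Pucci operators. Part (ii) contains the source uniqueness theorems of \cite{LL} and \cite{LLW}. The required solutions are given by Proposition 2.1 of each paper, with $N=5$, and the injectivity of $DG$ assumed in \cite{LLW} implies our condition on multiples of the identity. We need data on one arc only, and we do not need homogeneity or boundary information about the source.
\item We do not treat equations depending on $u$ or $\nabla u$, and the proof is two-dimensional. In higher dimensions, uniqueness for smooth metrics and nonuniqueness for bounded measurable conductivities have been announced in \cite{OA1,OA2}. Neither is used here.
\end{enumerate}
\end{remark}

\medskip\noindent\textbf{Outline of the proof.}
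\begin{itemize}
\item \emph{The linear problem.} We enlarge $\Omega$ across $\Gamma$ and map the new domain to a half-plane. After reflection, gradients of solutions become symmetric solutions of a real-linear Beltrami system. The argument of \cite{AP} uses the phases $\lambda\zeta$, $\lambda\in\C$, and a $\op$-equation in $\lambda$. With our data only phases that are real on the real axis can be measured, so that equation is lost.

We use instead the phases $t_1\zeta+t_2\zeta^2$ with $t\in\R^2$. The corresponding complex geometrical optics (CGO) solutions satisfy
\[
\p_{t_2}\Psi=\p_{t_1}^2\Psi+q(t)\Psi,
\]
where $q$ is real and is determined by the data. The derivation is the classical one for Baker--Akhiezer functions \cite{Kri,SW}. By Sturm's principle, multiple zeros of real solutions of this equation have positive index. This replaces the argument principle, and allows us to follow the scheme of \cite{AP}: subexponential asymptotics, followed by a degree argument for logarithms of CGO solutions. It identifies the two systems up to a quasiconformal map and a matrix factor. The non-divergence structure makes both trivial.

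\item \emph{The nonlinear problem.} The solution maps are Lipschitz, hence differentiable at almost every boundary value. Their derivatives solve linear equations with measurable coefficients, so they agree by Theorem~\ref{thm:linear}. Integration gives Theorem~\ref{thm:local}. It remains to show that the solutions which vanish outside $\Gamma$ detect every matrix in the zero set of $F(x,\cdot)$, however large. We obtain each such matrix by blowing up a four-parameter family of solutions with a boundary pole.
\end{itemize}

\subsection{Organization of the article}

Section~\ref{sec:prel} contains the forward theory and the reflection. In Section~\ref{sec:cgo} we construct the CGO solutions and find their asymptotics. Section~\ref{sec:poles} studies solutions with a boundary pole. Theorem~\ref{thm:linear} is proved in Section~\ref{sec:linear}, and the nonlinear results in Section~\ref{sec:nonlinear}.

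\section{Preliminaries}\label{sec:prel}

\subsection{Notation and quasiregular maps}

We identify $\R^2$ with $\C$, and set $\p=\frac12(\p_1-\ii\p_2)$ and $\op=\frac12(\p_1+\ii\p_2)$. The upper half-plane is $\Hp$, and $B_R=\{|\zeta|<R\}$. We write $M:M'=\tr(M^TM')$, and $J$ is the matrix of rotation by $\pi/2$. For a polynomial $Q$, the Euclidean norm of its coefficients is $\|Q\|$. A function $g$ on $\C$ is \emph{symmetric} if $g(\bar\zeta)=\overline{g(\zeta)}$.

Let $0<k<1$. A map $f\in W^{1,2}_{\rm loc}$ is \emph{$k$-quasiregular} if $|\op f|\leq k|\p f|$ a.e., and \emph{$k$-quasiconformal} if it is also a homeomorphism. Quasiregularity for some $k$ is equivalent to $|Df|^2\leq C\det Df$ a.e. We use the following standard facts; see \cite[Chapters 3--5]{AIM}.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} A quasiregular map has the Stoilow factorization $h\circ\chi$, with $h$ holomorphic and $\chi$ quasiconformal. Thus a quasiregular map on a domain is constant if it is constant on a nonempty open subset. A quasiconformal map defined on $\C$ is onto $\C$, and both it and its inverse have polynomial growth.
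\item\label{Q2} Quasiregular maps are differentiable a.e. Quasiconformal maps and their inverses preserve null sets and have positive Jacobian a.e. For some $p=p(k)>2$, the $W^{1,p}$ norm of a $k$-quasiregular map on a compact subset is bounded by a constant times its $L^2$ norm.
\item\label{Q3} Locally uniform limits of $k$-quasiregular maps are $k$-quasiregular. A sequence of $k$-quasiconformal maps fixing $0$ and $1$, defined on discs exhausting $\C$, has a subsequence converging locally uniformly to a quasiconformal map of $\C$.
\item\label{Q4} Let $\mathscr C\omega=\frac1{\pi\zeta}*\omega$ and $\mathscr S=\p\mathscr C$, so that $\op\mathscr C\omega=\omega$. We may choose $p>2$ with $k\|\mathscr S\|_{L^p\to L^p}<1$. If $\omega\in L^p(B_R)$, then $\mathscr C\omega$ is H\"older continuous, holomorphic outside $\overline{B_R}$ and $O(1/\zeta)$ at infinity, with bounds in terms of $\|\omega\|_{L^p}$. If $|\kappa|\leq k\mathbf 1_{B_R}$, then $\chi=\zeta+\mathscr C(I-\kappa\mathscr S)^{-1}\kappa$ is the unique $W^{1,2}_{\rm loc}$ solution of $\op\chi=\kappa\p\chi$ with $\chi=\zeta+O(1/\zeta)$. This \emph{principal solution} is quasiconformal. For fixed $k$ and $R$, the principal solutions form a compact set for uniform convergence.
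\end{enumerate}

\subsection{Well-posedness}

The Hessian of a real function $u$ is determined by the pair $(\p\op u,\p^2u)\in\R\times\C$, and its eigenvalues are $2(\p\op u\pm|\p^2u|)$. By \eqref{eq:elliptic}, the equation $F(x,D^2u)=0$ can be solved uniquely for $\p\op u$. It becomes
\begin{equation}\label{eq:H}
\p\op u=H(x,\p^2u).
\end{equation}
The real function $H$ is measurable in $x$, and $|H(x,0)|\leq|F(x,0)|/(4\lambda_0)$. If $M$ is the difference of two zeros of $F(x,\cdot)$, then \eqref{eq:elliptic} gives $\lambda_0\tr M^\pm\leq\lambda_1\tr M^\mp$ for its positive and negative parts. Hence
\begin{equation}\label{eq:structure}
|H(x,w)-H(x,w')|\leq k|w-w'|,\qquad H(\cdot,0)\in L^2,
\end{equation}
for any $k\geq(\lambda_1-\lambda_0)/(\lambda_1+\lambda_0)$. A real function $H(x,w)$ that is measurable in $x$ and satisfies \eqref{eq:structure} with some $k<1$ is called a \emph{structure function}. When several occur, we use a common $k$.

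Linear equations correspond to $H(x,w)=\re(\mu(x)w)$ with $|\mu|\leq k$. We write
\[
L_\mu v=\p\op v-\re(\mu\,\p^2v)=\tfrac14\,a_\mu:D^2v,\qquad
a_\mu=\begin{pmatrix}1-\re\mu&-\im\mu\\-\im\mu&1+\re\mu\end{pmatrix}.
\]
Every positive definite matrix is a positive multiple of exactly one $a_\mu$.

The following result is classical. We include the short proof.

\begin{proposition}[Well-posedness]\label{prop:wellposed}
Let $O\subset\R^2$ be a smooth bounded domain.
\begin{enumerate}[label=\rm(\roman*)]
\item If $v\in W^{2,2}(O)$ is real and $|\p\op v|\leq k|\p^2v|+|h|$, then
\begin{equation}\label{eq:apriori}
\|v\|_{W^{2,2}(O)}\leq C(k,O)\big(\|h\|_{L^2(O)}+\|v\|_{H^{3/2}(\p O)}\big).
\end{equation}
\item Let $H$ be a structure function on $O$. For real $h\in L^2(O)$ and $\varphi\in H^{3/2}(\p O)$, there is a unique real $u\in W^{2,2}(O)$ with $\p\op u=H(x,\p^2u)+h$ and $u|_{\p O}=\varphi$. The map $(h,\varphi)\mapsto u$ is Lipschitz.
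\end{enumerate}
\end{proposition}

\begin{proof}
For (i), subtract an extension of the trace, so that $v|_{\p O}=0$. There is a measurable $\mu$ with $|\mu|\leq k$ and $|L_\mu v|\leq|h|$. The Aleksandrov maximum principle \cite[Theorem 9.1]{GT} gives $\|v\|_{L^\infty}\leq C\|h\|_{L^2}$. With $\varkappa$ the curvature of $\p O$, integration by parts \cite[Section 3.1]{Gri} gives
\[
4\int_O\big(|\p\op v|^2-|\p^2v|^2\big)\,dx=\int_O\det D^2v\,dx=\frac12\int_{\p O}\varkappa\,(\p_\nu v)^2\,dS.
\]
By the trace and interpolation inequalities,
\[
\|\p^2v\|_{L^2}^2\leq\big(k\|\p^2v\|_{L^2}+\|h\|_{L^2}\big)^2+\epsilon\|D^2v\|_{L^2}^2+C_\epsilon\|v\|_{L^2}^2 .
\]
Since $k<1$ and $|D^2v|\leq C(|\p^2v|+|h|)$, a small $\epsilon$ gives \eqref{eq:apriori}.

In (ii), uniqueness and Lipschitz dependence follow by applying (i) to a difference. For existence, replace $H$ by $\sigma H$, $0\leq\sigma\leq1$. The case $\sigma=0$ is Poisson's equation. Suppose that the problem is solvable at $\sigma$ for all $h$, and move $(\sigma'-\sigma)H(x,\p^2u)$ into $h$. The contraction principle gives solvability at $\sigma'$ when $|\sigma'-\sigma|$ is less than a constant depending only on $k$ and $O$. Finitely many steps reach $\sigma=1$.
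\end{proof}

\subsection{Extension of the domain and reflection}

Choose an open arc $\Gamma'$ whose closure is a proper subset of $\Gamma$. Move the boundary outwards along its normal by a small smooth nonnegative function that is positive exactly on $\Gamma'$. This gives a smooth bounded simply connected domain $D\supset\Omega$ with $D\cap\p\Omega=\Gamma'$. Structure functions on $\Omega$, and coefficients $\mu$, are extended to $D$ by zero. Thus the equation in $D\setminus\overline\Omega$ is Laplace's equation.

Fix $x_\infty\in\p D\setminus\overline\Omega$ and a conformal map $\rho:D\to\Hp$ with $\rho(x_\infty)=\infty$. By the Kellogg--Warschawski theorem, $\rho$ extends to a smooth diffeomorphism of $\overline D$ onto the closure of $\Hp$ in the Riemann sphere. Fix $R$ with $\rho(\overline\Omega)\subset B_R$.

Let $\mathcal W$ be the space of real functions on $D$ that are in $W^{2,2}$ outside every neighborhood of $x_\infty$ and vanish on $\p D\setminus\{x_\infty\}$. The trace of $v\in\mathcal W$ on $\p\Omega$ is supported in $\overline{\Gamma'}$. By mollification,
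\begin{equation}\label{eq:trace}
v|_{\p\Omega}\text{ is a limit in }H^{3/2}(\p\Omega)\text{ of functions in }C_c^\infty(\Gamma).
\end{equation}

\begin{lemma}\label{lem:transfer}
Suppose that $L_{\mu_1}$ and $L_{\mu_2}$ have the same local DN map. If $v_1\in\mathcal W$ and $L_{\mu_1}v_1=0$ in $D$, there is $v_2\in\mathcal W$ with $L_{\mu_2}v_2=0$ in $D$ and $v_2=v_1$ in $D\setminus\overline\Omega$.
\end{lemma}

\begin{proof}
In $\Omega$, let $v_2$ solve the second equation with the trace of $v_1$. By \eqref{eq:trace} and Proposition~\ref{prop:wellposed}, the normal derivatives agree on $\Gamma$. Hence $v_2-v_1$ and its gradient vanish on $\Gamma$, and its extension by zero belongs to $W^{2,2}(D)$.
\end{proof}

For $v\in\mathcal W$, define $g[v]=2\ii\,\p(v\circ\rho^{-1})$ in $\Hp$. If $v=\im h(\rho)$ with $h$ holomorphic, then $g[v]=h'$. The boundary condition says that $g[v]$ has real trace on $\R$. It therefore has a symmetric extension in $W^{1,2}_{\rm loc}(\C)$, again denoted by $g[v]$. Given $\mu$, define symmetric functions $\alpha,\beta$ by
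\[
\alpha\circ\rho=\mu\,(\rho')^2/|\rho'|^2,\qquad \beta\circ\rho=\mu\,\rho''/|\rho'|^2 .
\]
They are supported in $B_R$, and $|\alpha|\leq k$, $|\beta|\leq C$ with $C$ independent of $\mu$.

\begin{lemma}\label{lem:reflection}
The map $v\mapsto g[v]$ is a bijection from the solutions of $L_\mu v=0$ in $\mathcal W$ to the symmetric solutions in $W^{1,2}_{\rm loc}(\C)$ of
\begin{equation}\label{eq:system}
\op g=\ii\im(\alpha\,\p g+\beta g).
\end{equation}
\end{lemma}

\begin{proof}
For $g=g[v]$, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{gathered}
2\ii\,\p v=\rho'\,(g\circ\rho),\qquad
2\ii\,\p\op v=|\rho'|^2(\op g)\circ\rho,\\
2\ii\,\p^2v=(\rho')^2(\p g)\circ\rho+\rho''(g\circ\rho).
\end{gathered}
\end{equation}
Thus $L_\mu v=0$ is equivalent to \eqref{eq:system} in $\Hp$. The system is invariant under $g(\zeta)\mapsto\overline{g(\bar\zeta)}$, so it then holds in $\C$. Conversely, a symmetric solution has $\re\op g=0$. Hence the form $\im(g\,d\zeta)$ is closed, and its primitive is constant on $\R$. The primitive that vanishes on $\R$, composed with $\rho$, is the unique $v\in\mathcal W$ with $g[v]=g$.
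\end{proof}

\section{Complex geometrical optics solutions}\label{sec:cgo}

For $t=(t_1,t_2)\in\R^2$, put
\[
\theta_t(\zeta)=t_1\zeta+t_2\zeta^2 .
\]
A dot denotes $\p_{t_1}$. Let $\mathcal K$ be the set of symmetric principal solutions in \ref{Q4}. Each $\chi\in\mathcal K$ maps $\Hp$ onto itself and has an expansion $\chi=\zeta+c_\chi/\zeta+O(\zeta^{-2})$ with $c_\chi\in\R$. Since $\mathcal K$ is compact, the images of a compact subset of $\Hp$ under all $\chi\in\mathcal K$ lie in one compact subset of $\Hp$. For the same reason, the images of two fixed distinct points are uniformly separated.

\subsection{A factorization}

We use the following form of the representation theorem of Bers and Nirenberg \cite{BN}.

\begin{lemma}\label{lem:factor}
Let $g\in W^{1,2}_{\rm loc}(\C)$ solve \eqref{eq:system}. Suppose that $g=e^{\theta_t}(Q+O(1/\zeta))$ at infinity, where $Q$ is a polynomial of degree at most three. If $Q=0$, then $g=0$. If $g$ is symmetric, then
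\begin{equation}\label{eq:factor}
g=e^{s}\,T(\chi)\exp\big(\theta_t(\chi)-2c_\chi t_2\big),
\end{equation}
where $\chi\in\mathcal K$, $s=\mathscr C\omega$ with $\|\omega\|_{L^p(B_R)}\leq C$, and $T$ is a real polynomial with the same degree and leading coefficient as $Q$. Moreover,
\begin{equation}\label{eq:norms}
C^{-1}(1+|t|)^{-C}\|Q\|\leq\|T\|\leq C(1+|t|)^C\|Q\|.
\end{equation}
The constant $C$ depends only on $k$, $\Omega$, $\rho$ and $R$.
\end{lemma}

\begin{proof}
Write \eqref{eq:system} as $\op g=\tilde\alpha\,\p g+\tilde\beta g$, where $\tilde\alpha,\tilde\beta$ depend on $g$ and satisfy $|\tilde\alpha|\leq|\alpha|$, $|\tilde\beta|\leq|\beta|$. Let $\chi$ be the principal solution for $\tilde\alpha$, and put $s=\mathscr C(I-\tilde\alpha\mathscr S)^{-1}\tilde\beta$. Then $\op s=\tilde\alpha\,\p s+\tilde\beta$. Since $\nabla s\in L^p$, the function $e^{-s}g$ is in $W^{1,2}_{\rm loc}$, and it solves the same Beltrami equation as $\chi$. By Stoilow's theorem, $g=e^sh(\chi)$ with $h$ entire. If $g$ is symmetric, we choose $\tilde\alpha,\tilde\beta$ symmetric. Then $\chi$, $s$ and $h$ are symmetric.

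Define the entire function $T=h\exp(-\theta_t+2c_\chi t_2)$, where $c_\chi$ is the coefficient of $1/\zeta$ in $\chi$. Then \eqref{eq:factor} holds, and
\begin{equation}\label{eq:stilde}
e^{-\theta_t}g=e^{\tilde s}\,T(\chi),\qquad
\tilde s=s+t_1(\chi-\zeta)+t_2(\chi^2-\zeta^2-2c_\chi).
\end{equation}
The function $\tilde s$ is holomorphic outside $\overline{B_R}$, vanishes at infinity, and is bounded by $C(1+|t|)$ on $|\zeta|=2R$. By Liouville's theorem, $T$ is a polynomial with the same degree and leading coefficient as $Q$, and $T=0$ if $Q=0$.

Finally, $Q$ is the polynomial part at infinity of $e^{\tilde s}T(\chi)$. For fixed $\tilde s$ and $\chi$, the map $T\mapsto Q$ is triangular with unit diagonal. Cauchy's estimates for the Laurent coefficients of $\tilde s$ and $\chi$ bound its entries by $C(1+|t|)^3$. This gives \eqref{eq:norms}.
\end{proof}

We will also use two elementary facts. If $T\neq0$ is a real polynomial of degree at most one and $w\in\Hp$, then
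\begin{equation}\label{eq:degreeone}
|T'(w)/T(w)|\leq1/\im w,\qquad C^{-1}\|T\|\leq|T(w)|\leq C\|T\|,
\end{equation}
where $C$ is uniform for $w$ in compact subsets of $\Hp$.

\subsection{The construction of CGOs and their heat equation}

\begin{proposition}[CGO solutions]\label{prop:cgo}
For each $t\in\R^2$, the system \eqref{eq:system} has a unique solution $\Psi(\cdot,t)=e^{\theta_t}(1+O(1/\zeta))$. It is symmetric and has no zeros. It is real analytic in $t$, and its $t$-derivatives are jointly continuous and solve \eqref{eq:system}. Write
\[
\Psi=e^{\theta_t}\big(1+m(t)/\zeta+O(\zeta^{-2})\big).
\]
Then $m$ is real-valued and real analytic, $|m(t)|\leq C(1+|t|)$, and
\begin{gather}
\p_{t_2}\Psi=\p_{t_1}^2\Psi+q(t)\Psi\quad\text{in }\C\times\R^2,\qquad q=-2\dot m,\label{eq:heat}\\
\im(\dot\Psi/\Psi)>0\quad\text{in }\Hp\times\R^2.\label{eq:herglotz}
\end{gather}
\end{proposition}

\begin{proof}
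Uniqueness follows from Lemma~\ref{lem:factor}, and symmetry follows from uniqueness. Set $\Psi=e^{\theta_t}(1+r)$, where $r=\mathscr C\omega$ and $\omega\in L^p(B_R)$. The system becomes
\[
\omega=\ii e^{-\theta_t}\im\Big(e^{\theta_t}\big[\alpha\,\mathscr S\omega+(\alpha\theta_t'+\beta)(1+\mathscr C\omega)\big]\Big).
\]
Regard $L^p(B_R)$ as a real Banach space. The term containing $\mathscr S$ has norm less than one, and the term containing $\mathscr C$ is compact. Hence the equation is Fredholm of index zero. A solution of the homogeneous equation gives the solution $e^{\theta_t}\mathscr C\omega$ of \eqref{eq:system}, which vanishes by Lemma~\ref{lem:factor}. The equation is therefore uniquely solvable. Its operators depend real analytically on $t$, and so does $\omega$. This gives the assertions on $t$-derivatives, because \eqref{eq:system} is real-linear and independent of $t$. It also gives the analyticity of $m=\pi^{-1}\int\omega$, which is real by symmetry.

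Lemma~\ref{lem:factor} with $Q=T=1$ gives $1+r=e^{\tilde s}$. Thus $\Psi$ has no zeros and $|m(t)|\leq C(1+|t|)$. Next,
\[
\p_{t_2}\Psi-\p_{t_1}^2\Psi=e^{\theta_t}(\p_{t_2}r-2\zeta\dot r-\ddot r)=e^{\theta_t}\big(q+O(1/\zeta)\big).
\]
Since $q$ is real, $\p_{t_2}\Psi-\p_{t_1}^2\Psi-q\Psi$ solves \eqref{eq:system}. It vanishes by Lemma~\ref{lem:factor}.

For $(a,b)\in\R^2\setminus\{0\}$, the symmetric solution $a\Psi+b\dot\Psi$ satisfies the hypothesis of Lemma~\ref{lem:factor} with
\begin{equation}\label{eq:Qab}
Q=a+b(\zeta+m(t)).
\end{equation}
Its polynomial $T$ is real, nonzero and of degree at most one. Hence $a\Psi+b\dot\Psi$ has no zeros in $\Hp$, and $\dot\Psi/\Psi$ is never real on the connected set $\Hp\times\R^2$. Since $\dot\Psi/\Psi=\zeta+O(1/\zeta)$, we obtain \eqref{eq:herglotz}.
\end{proof}

The function $1+r$ is continuous and nonzero on the product of the Riemann sphere and $\R^2$. It has a continuous logarithm that vanishes at $\zeta=\infty$, and this logarithm equals $\tilde s$. We use the jointly continuous branch
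\begin{equation}\label{eq:log}
\log\Psi=\theta_t+\tilde s=s+\theta_t(\chi)-2c_\chi t_2 .
\end{equation}

\subsection{Asymptotic analysis}

Put
\[
\kappa=\frac{\alpha}{1+\sqrt{1-|\alpha|^2}},\qquad\text{so that}\qquad
|\kappa|\leq k,\quad \alpha=\frac{2\kappa}{1+|\kappa|^2}.
\]
Let $X\in\mathcal K$ be the principal solution of $\op X=\kappa\,\p X$, and set $\Theta_t(w)=\theta_t(w)-2c_Xt_2$. The map $X$ gives isothermal coordinates for the equation. The following result plays the role of the subexponential growth theorem in \cite{AP}.

\begin{proposition}\label{prop:asymptotics}
As $|t|\to\infty$,
\begin{align}
\log\Psi(\zeta,t)&=\Theta_t(X(\zeta))+o(|t|),\label{eq:asym1}\\
\log|a\Psi(\zeta,t)+b\dot\Psi(\zeta,t)|&=\re\Theta_t(X(\zeta))+o(|t|),\label{eq:asym2}
\end{align}
uniformly for $\zeta$ in compact subsets of $\Hp$ and real $a,b$ with $a^2+b^2=1$.
\end{proposition}

\begin{proof}
Factor $g=a\Psi+b\dot\Psi$ as in \eqref{eq:factor}. By \eqref{eq:Qab}, the bound for $m$, \eqref{eq:norms} and \eqref{eq:degreeone}, we have $\log|T(\chi)|=O(\log|t|)$ locally uniformly in $\Hp$. The function $s$ is uniformly bounded. In view of \eqref{eq:log}, it suffices to prove that $\chi\to X$ uniformly as $|t|\to\infty$. This also gives $c_\chi\to c_X$.

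Take any sequence of parameters $(a,b,t)$ with $|t|\to\infty$; we omit its index. After passing to a subsequence, $\chi\to\chi_\infty\in\mathcal K$ and $t/|t|\to\tau$. We must show that $\chi_\infty=X$.

Fix a disc $B\Subset\Hp$ and write $g=e^{|t|\gamma}$ on $B$. By \eqref{eq:factor} and \eqref{eq:degreeone},
\begin{equation}\label{eq:weak}
\nabla\gamma=\theta_{t/|t|}'(\chi)\nabla\chi+O_{L^2(B)}(|t|^{-1})\rightharpoonup\theta_\tau'(\chi_\infty)\nabla\chi_\infty\quad\text{in }L^2(B).
\end{equation}
Put $E=\bar g/g$, which has modulus one. Division of \eqref{eq:system} by $|t|g$ gives
\begin{equation}\label{eq:gamma}
2\op\gamma=\alpha\,\p\gamma-\bar\alpha E\,\overline{\p\gamma}+O_{L^\infty}(|t|^{-1}).
\end{equation}
By a diagonal argument, we may assume that for every integer $l$
\[
E^l\p\gamma\rightharpoonup\mathsf p_l,\qquad E^l\op\gamma\rightharpoonup\mathsf q_l\quad\text{in }L^2(B).
\]
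The norms of these limits are bounded independently of $l$.

We have
\[
|t|^{-1}\p(E^l)=-l\Big(E^l\p\gamma-\overline{E^{-l}\op\gamma}\Big),
\]
and the left-hand side tends to zero in distributions. This gives the first identity below. The second follows by multiplying \eqref{eq:gamma} by $E^l$:
\[
\mathsf p_l=\overline{\mathsf q_{-l}}\quad(l\neq0),\qquad
2\mathsf q_l=\alpha\mathsf p_l-\bar\alpha\,\overline{\mathsf p_{-l-1}}\quad(l\in\mathbb Z).
\]
Let $l\geq0$. Use the second identity at $l$, and its conjugate at $-l-1$. With the first identity they become
\[
2\mathsf q_l=\alpha\mathsf p_l-\bar\alpha\mathsf q_{l+1},\qquad
2\mathsf p_{l+1}=\bar\alpha\mathsf q_{l+1}-\alpha\mathsf p_l .
\]
Hence $\mathsf q_l=-\mathsf p_{l+1}$ and $\bar\alpha\mathsf p_{l+2}+2\mathsf p_{l+1}+\alpha\mathsf p_l=0$. For $d_l=\mathsf p_{l+1}+\kappa\mathsf p_l$, this recurrence reads $d_l=-\bar\kappa d_{l+1}$. Therefore $\|d_0\|_{L^2}\leq k^l\|d_l\|_{L^2}\to0$, and $\mathsf q_0=\kappa\mathsf p_0$.

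The function $\theta_\tau'(w)=\tau_1+2\tau_2w$ has no zeros in $\Hp$. Thus \eqref{eq:weak} gives $\op\chi_\infty=\kappa\,\p\chi_\infty$ in $B$. Since $B$ was arbitrary, this holds in $\Hp$, and by symmetry a.e.\ in $\C$. Uniqueness of the principal solution gives $\chi_\infty=X$.
\end{proof}

\section{Solutions with a boundary pole}\label{sec:poles}

Let $H$ be a structure function on $\Omega$, extended by zero to $D$. Let $\eta$ be a smooth function of $|\rho|$ that vanishes for $|\rho|\leq R$ and equals one for large $|\rho|$. For a real polynomial $P$ with $P(0)=0$, the function $\Delta(\eta\im P(\rho))$ is bounded. Also, $H=0$ on the support of $\eta$. Proposition~\ref{prop:wellposed} therefore gives a unique solution of \eqref{eq:H} in $D$ of the form
\begin{equation}\label{eq:uP}
u_P=\eta\im P(\rho)+u_P',\qquad u_P'\in W^{2,2}(D)\cap W_0^{1,2}(D).
\end{equation}
It belongs to $\mathcal W$, and by \eqref{eq:apriori} it does not depend on $\eta$. Near infinity, $u_P'\circ\rho^{-1}$ is bounded and harmonic and vanishes on $\R$. By reflection,
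\begin{equation}\label{eq:guP}
g[u_P]=P'+O(\zeta^{-2}).
\end{equation}
Below, $P$ always denotes a real polynomial without constant term.

\subsection{Determination of the equation from a family of solutions}

A related question for global quasiconformal solutions of nonlinear Beltrami equations was answered in \cite{ACFJ} under regularity assumptions on the structure function. The next proposition needs no such assumptions.

\begin{proposition}\label{prop:family}
Let $H$ be as above, and let $\widetilde H$ be any structure function on $D$. Suppose that $\p\op u_P=\widetilde H(x,\p^2u_P)$ a.e.\ for every $P$ of degree at most four. Then $\widetilde H(x,\cdot)=H(x,\cdot)$ for a.e.\ $x\in D$.
\end{proposition}

\begin{proof}
Let $u_0$ correspond to $P=0$. Replace $u_P$ by $u_P-u_0$ and $H(x,w)$ by $H(x,w+\p^2u_0)-\p\op u_0$, and change $\widetilde H$ in the same way. We may thus assume that $u_0=0$ and $H(\cdot,0)=\widetilde H(\cdot,0)=0$.

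\smallskip
\emph{Step 1. Interpolation at two points.} We claim that for distinct $x_0,x_1\in D$ the map
\begin{equation}\label{eq:interpolation}
\{P:\deg P\leq4\}\cong\R^4\to\C^2,\qquad P\mapsto(\p u_P(x_0),\p u_P(x_1)),
\end{equation}
is onto. By \eqref{eq:structure}, a difference $v=u_{P_1}-u_{P_2}$ solves $L_\mu v=0$ for some $\mu$ with $|\mu|\leq k\mathbf 1_\Omega$. By \eqref{eq:guP} and Lemma~\ref{lem:factor} with $t=0$,
\begin{equation}\label{eq:difference}
g[v]=e^sT(\chi),
\end{equation}
where $T$ is real, $\deg T\leq3$, and $\|T\|$ is comparable to $\|P_1-P_2\|$. The points $\chi(\rho(x_0))$, $\chi(\rho(x_1))$ and their conjugates are four bounded and uniformly separated points. Since $|T(\bar w)|=|T(w)|$, Lagrange interpolation and \eqref{eq:chain} show that $|\p v(x_0)|+|\p v(x_1)|$ is comparable to $\|P_1-P_2\|$, with constants independent of $P_1,P_2$. Hence \eqref{eq:interpolation} is bi-Lipschitz. Its image is closed, and it is open by invariance of domain. This proves the claim.

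\smallskip
\emph{Step 2. The blow-up.} Let $x_0$ be a Lebesgue point of $H(\cdot,w)$ and $\widetilde H(\cdot,w)$ for all $w\in\mathbb Q+\ii\mathbb Q$. We also require that $H_0=H(x_0,\cdot)$ and $\widetilde H_0=\widetilde H(x_0,\cdot)$ are $k$-Lipschitz and vanish at zero. Almost every point has these properties.

Fix $\sigma\in\C\setminus\{0\}$. For small $\epsilon>0$, Step 1 gives $P_\epsilon$ such that
\[
f_\epsilon(z)=\epsilon^{-1}(\p u_{P_\epsilon})(x_0+\epsilon z)\quad\text{satisfies}\quad f_\epsilon(0)=0,\quad f_\epsilon(1)=\sigma.
\]
Apply \eqref{eq:difference} to $v=u_{P_\epsilon}$, and put $\xi_\epsilon=\chi\circ\rho$ and $w_\epsilon=\xi_\epsilon(x_0)\in\Hp$. The real polynomial $T$ is nonzero and vanishes at $w_\epsilon$. Thus $T(w)=(w-w_\epsilon)(w-\bar w_\epsilon)T_1(w)$, with $T_1$ real and of degree at most one. Consequently,
\[
\p u_{P_\epsilon}=(\xi_\epsilon-w_\epsilon)E_\epsilon,\qquad
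E_\epsilon=(2\ii)^{-1}\rho'\,e^{s\circ\rho}(\xi_\epsilon-\bar w_\epsilon)T_1(\xi_\epsilon).
\]
The functions $s$ and $\chi$ are equicontinuous. Together with \eqref{eq:degreeone}, this gives $E_\epsilon(x_0+\epsilon z)/E_\epsilon(x_0)\to1$ locally uniformly. Hence
\[
f_\epsilon(z)=\sigma\,\frac{\xi_\epsilon(x_0+\epsilon z)-\xi_\epsilon(x_0)}{\xi_\epsilon(x_0+\epsilon)-\xi_\epsilon(x_0)}\,(1+o(1)).
\]
By \ref{Q3}, along a sequence $\epsilon\to0$ the maps $f_\epsilon$ converge locally uniformly to a quasiconformal map $f$ of $\C$, with $f(0)=0$ and $f(1)=\sigma$.

\smallskip
\emph{Step 3. The equation of the limit.} We have $\op f_\epsilon=H(x_0+\epsilon z,\p f_\epsilon)$. Thus $f_\epsilon$ is $k$-quasiregular, and $\p f_\epsilon$ is bounded in $L^p_{\rm loc}$ by \ref{Q2}. Put $h_\epsilon=\op f_\epsilon-H_0(\p f_\epsilon)$. The choice of $x_0$ and \eqref{eq:structure} imply, for each $K>0$,
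\[
\sup_{|w|\leq K}|H(x_0+\epsilon z,w)-H_0(w)|\to0\quad\text{in }L^1_{\rm loc}.
\]
Hence $h_\epsilon\to0$ locally in measure. Since $|h_\epsilon|\leq2|\p f_\epsilon|$ and $p>2$, also $h_\epsilon\to0$ in $L^2_{\rm loc}$.

The difference $d=f_\epsilon-f_{\epsilon'}$ satisfies $|\op d|\leq k|\p d|+|h_\epsilon|+|h_{\epsilon'}|$. For a cutoff $\vartheta\in C_c^\infty(\C)$, the identity $\|\p(\vartheta d)\|_{L^2}=\|\op(\vartheta d)\|_{L^2}$ gives
\[
(1-k)\|\vartheta\,\p d\|_{L^2}\leq C\|d\,\nabla\vartheta\|_{L^2}+\|\vartheta h_\epsilon\|_{L^2}+\|\vartheta h_{\epsilon'}\|_{L^2}.
\]
Thus $f_\epsilon\to f$ in $W^{1,2}_{\rm loc}$, and $\op f=H_0(\p f)$. The same argument gives $\op f=\widetilde H_0(\p f)$.

\smallskip
\emph{Step 4. The limit is linear.} The equation for $f$ is translation invariant. Hence, for $z'\neq0$, the map $f(\cdot+z')-f$ is quasiregular on $\C$. It has polynomial growth, and it has no zeros because $f$ is injective. By \ref{Q1}, its holomorphic factor is a polynomial without zeros. The map is therefore constant, and $f(z+z')=f(z)+f(z')$. It follows that $f(z)=wz+\tau\bar z$, where
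\[
\tau=H_0(w)=\widetilde H_0(w),\qquad w+H_0(w)=\sigma.
\]
Given $w_*\neq0$, choose $\sigma=w_*+H_0(w_*)\neq0$. The map $w\mapsto w+H_0(w)$ is injective because $k<1$. Thus $w=w_*$, and $H_0(w_*)=\widetilde H_0(w_*)$.
\end{proof}

For the linear equation $L_\mu v=0$, we write $v_P$ in place of $u_P$. It depends linearly on $P$.

\begin{corollary}\label{cor:span}
Let $b:D\to\Sym$ be measurable. If $b:D^2v_P=0$ a.e.\ for every $P$, then $b(x)\in\R\,a_\mu(x)$ for a.e.\ $x\in D$.
\end{corollary}

\begin{proof}
For small $\epsilon>0$, the matrix $\tilde a=a_\mu+\epsilon b/(1+|b|)$ is bounded and uniformly positive definite, and $\tilde a:D^2v_P=0$. Proposition~\ref{prop:family} shows that $\tilde a$ is a multiple of $a_\mu$.
\end{proof}

\subsection{Unique continuation and Runge approximation}

\begin{lemma}\label{lem:ucp}
Let $O\subset D$ be connected and open, and let $w\in L^2(O;\R)$ satisfy $\p_{ij}(a_\mu^{ij}w)=0$. If $w$ vanishes on a nonempty open subset of $O$, then $w=0$.
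\end{lemma}

\begin{proof}
By connectedness, it suffices to treat a disc $O$ containing a disc $O'$ on which $w=0$. The row-wise divergence of $wa_\mu$ is a divergence free vector field in $H^{-1}$. It equals $-J\nabla\omega$ for some $\omega\in L^2_{\rm loc}(O)$, and we may take $\omega=0$ on $O'$. The rows of $wa_\mu+\omega J$ are divergence free. Hence $wa_\mu+\omega J=\Cof DV$ for some $V\in W^{1,2}_{\rm loc}(O;\R^2)$. Now
\[
\det DV=w^2\det a_\mu+\omega^2\geq C^{-1}|DV|^2 .
\]
Thus $V$ is quasiregular and constant on $O'$. By \ref{Q1} it is constant, and $w=0$.
\end{proof}

The usual duality argument now gives a Runge property.

\begin{lemma}\label{lem:runge}
Let $B\Subset D$ be a disc. Every real solution $v\in W^{2,2}(B)$ of $L_\mu v=0$ is a limit in $W^{2,2}(B)$ of functions $v_P$.
\end{lemma}

\begin{proof}
Let $\ell\in W^{2,2}(B)^*$ annihilate all $v_P$. By Proposition~\ref{prop:wellposed}, $L_\mu$ is an isomorphism from $W^{2,2}(D)\cap W_0^{1,2}(D)$ to $L^2(D)$. Hence there is $w\in L^2(D)$ with
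\begin{equation}\label{eq:dual}
\ell(u|_B)=\int_Dw\,L_\mu u\,dx\quad\text{for all }u\in W^{2,2}(D)\cap W_0^{1,2}(D).
\end{equation}
Choose $R'>R$ with $\rho(\overline B)\subset B_{R'}$. The coordinate $-1/\rho$ maps $\{|\rho|>R'\}$ to a half-disc. Test \eqref{eq:dual} with odd test functions on the full disc. Conformal invariance of $\Delta u\,dx$ and Weyl's lemma show that the odd extension of $w$ is harmonic on this disc. Thus, with $\rho=re^{\ii\vartheta}$,
\[
w=\sum_{n\geq1}w_nr^{-n}\sin n\vartheta\quad\text{for }r>R'.
\]
Take $P=\zeta^n$ in \eqref{eq:uP}, with $\eta$ supported in $\{r>R'\}$. Green's formula on a half-annulus gives
\[
0=\ell(v_P|_B)=\ell(u_P'|_B)=-\frac14\int_Dw\,\Delta(\eta\,r^n\sin n\vartheta)\,dx=-\frac{\pi n}4\,w_n .
\]
Hence $w=0$ near $x_\infty$. By \eqref{eq:dual} and Lemma~\ref{lem:ucp}, $w=0$ in $D\setminus\overline B$. Extend $v$ to a compactly supported function in $W^{2,2}(D)$. Then \eqref{eq:dual} gives $\ell(v)=\int_Bw\,L_\mu v\,dx=0$. The Hahn--Banach theorem completes the proof.
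\end{proof}

\section{Unique determination of the linear equation}\label{sec:linear}

\subsection{The index of a multiple zero}

The next lemma is a topological form of Sturm's principle that the number of zeros of a solution of a heat equation drops at a multiple zero; compare \cite{Ang}. We orient $\R^2$ by $(t_1,t_2)$. The index of an isolated zero of a continuous complex function is its winding number along a small positively oriented curve around that zero.

\begin{lemma}\label{lem:sturm}
Let $q$ and $y\not\equiv0$ be real-valued and real analytic on $\R^2$, and suppose that $\p_{t_2}y=\p_{t_1}^2y+qy$. Then every zero of $Z=y-\ii\dot y$ is isolated and has index at least one.
\end{lemma}

\begin{proof}
Translate the zero to the origin. Give $t_1$ weight one and $t_2$ weight two. The lowest homogeneous part of the Taylor series of $y$ has weight $n\geq2$ and solves the heat equation without potential. It is therefore $ch_n$, where $c\neq0$ and
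\[
h_n(t)=\sum_{0\leq j\leq n/2}\frac{n!}{j!\,(n-2j)!}\,t_1^{n-2j}t_2^j .
\]
For $t_2<0$, the function $h_n(\cdot,t_2)$ is a rescaled Hermite polynomial, and has $n$ simple real zeros. For $t_2>0$, it has no real zero if $n$ is even, and one simple real zero if $n$ is odd. Also $h_n(t_1,0)=t_1^n$. Hence $Z_n=h_n-\ii\dot h_n$ vanishes only at the origin.

Let $K=[-L,L]\times[-1,1]$, with $L$ so large that $h_n\neq0$ for $|t_1|\geq L$, $|t_2|\leq1$. On $\p K$, the function $Z_n$ meets the imaginary axis exactly at the zeros of $h_n$. At such a point,
\[
\p_{t_1}\arg Z_n=\im\frac{\dot h_n-\ii\ddot h_n}{-\ii\dot h_n}=1.
\]
The lower edge is traversed with $t_1$ increasing, and gives $n$ counterclockwise crossings. The upper edge gives one clockwise crossing if $n$ is odd, and none otherwise. The winding number is half the signed number of crossings, so it equals $\lfloor n/2\rfloor\geq1$.

Finally, $\epsilon^{-n}y(\epsilon t_1,\epsilon^2t_2)\to ch_n$ in $C^1(K)$ as $\epsilon\to0$. Thus $Z$ has no zeros on the small parabolic dilates of $\p K$, which fill a punctured neighborhood of the origin. Winding numbers are unchanged when the real and imaginary parts are multiplied by positive constants, or the function by $c$. Hence the index of $Z$ is $\lfloor n/2\rfloor$.
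\end{proof}

\subsection{Determination up to a quasiconformal map and a matrix factor}

For the rest of this section, assume that $L_{\mu_1}$ and $L_{\mu_2}$ have the same local DN map. A subscript $j$ refers to the objects constructed from $\mu_j$.

\begin{lemma}\label{lem:data}
For $|\zeta|>R$, we have $\Psi_1=\Psi_2$ and $X_1=X_2$. In particular, the two equations have the same $q$ and the same $\Theta_t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reflection}, $\Psi_1(\cdot,t)=g[v_1]$ for a solution $v_1\in\mathcal W$. Let $v_2$ be given by Lemma~\ref{lem:transfer}. Then $g[v_2]$ solves the second system and equals $\Psi_1$ for $|\zeta|>R$. By uniqueness it is $\Psi_2$. Thus $m_1=m_2$ and $q_1=q_2$. Formula \eqref{eq:asym1} with $t=(t_1,0)$ gives $\re X_1=\re X_2$ in $\Hp\setminus\overline{B_R}$. The function $X_1-X_2$ is holomorphic for $|\zeta|>R$ and vanishes at infinity, so it is zero there.
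\end{proof}

\begin{proposition}\label{prop:comparison}
Let $\Phi=\rho^{-1}\circ X_2^{-1}\circ X_1\circ\rho$, a quasiconformal map of $D$ onto itself. There is a continuous real matrix field $A$ on $D$ such that
\begin{equation}\label{eq:gauge}
(\nabla v_{2,P})\circ\Phi=A\,\nabla v_{1,P}\quad\text{in }D\text{ for every }P.
\end{equation}
On $\{|\rho|>R\}$, we have $\Phi=\mathrm{Id}$ and $A=I$.
\end{proposition}

\begin{proof}
For $w\in\Hp$, put $U_j(w,t)=\Psi_j(X_j^{-1}(w),t)$. By \eqref{eq:herglotz}, the numbers $U_j(w,t)$ and $\dot U_j(w,t)$ form a real basis of $\C$. Fix $e\in\{1,-\ii\}$. There is a unique $c_j(w)\in\C\setminus\{0\}$ such that the functions
\[
y_j(w,t)=\re\big(c_j(w)U_j(w,t)\big),\qquad Z_j=y_j-\ii\dot y_j
\]
satisfy $Z_j(w,0)=e$. It depends continuously on $w$. The function $Z_j$ has no zeros in $\Hp\times\R^2$. Let $\delta_j$ be the continuous logarithm of $Z_j/e$ with $\delta_j(w,0)=0$.

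\smallskip
\emph{Step 1. Asymptotics of the logarithms.} We claim that
\begin{equation}\label{eq:delta}
\delta_j(w,t)=\Theta_t(w)+o(|t|)
\end{equation}
locally uniformly in $w$. We have $|Z_j|=\max|\re(c_j(aU_j+b\dot U_j))|$, the maximum being over $a^2+b^2=1$. For a suitable such pair, $c_j(aU_j+b\dot U_j)$ is real. Thus $|Z_j|/|c_j|$ lies between the minimum and the maximum of $|aU_j+b\dot U_j|$. The real part of \eqref{eq:delta} follows from \eqref{eq:asym2}.

For the imaginary part, put $\xi=c_jU_j$ and $\tau=\dot U_j/U_j\in\Hp$. Then $Z_j=\re\xi-\ii\re(\tau\xi)$. If $Z_j$ were a negative multiple of $\xi$, we would have $\re\xi=0$, and then $Z_j=(\im\tau)\xi$, a contradiction. Hence $Z_j/\xi$ has a continuous argument bounded by $\pi$. It follows that $\im\delta_j(w,t)$ differs from $\im(\log U_j(w,t)-\log U_j(w,0))$ by at most $2\pi$. Now use \eqref{eq:asym1}.

\smallskip
\emph{Step 2. A degree argument in $t$.} We claim that
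\begin{equation}\label{eq:separation}
\delta_1(w',t)\neq\delta_2(w,t)\quad\text{if }w'\neq w\text{ and }t\neq0.
\end{equation}
Fix $w'\neq w$ in $\Hp$ and put $\mathcal D(t)=\delta_1(w',t)-\delta_2(w,t)$. By \eqref{eq:delta},
\[
\mathcal D(t)=(w'-w)\big(t_1+(w'+w)t_2\big)+o(|t|).
\]
Since $\im(w'+w)>0$, the leading term is an orientation preserving linear isomorphism from $\R^2$ to $\C$. Thus the zeros of $\mathcal D$ form a compact set, and $\mathcal D$ has winding number one on large circles.

By Lemma~\ref{lem:data} and \eqref{eq:heat}, the real analytic function $y=y_1(w',\cdot)-y_2(w,\cdot)$ solves $\p_{t_2}y=\p_{t_1}^2y+qy$. Moreover,
\[
y-\ii\dot y=Z_2(w,\cdot)\,(\exp\mathcal D-1).
\]
Since $\mathcal D$ is not constant, $y\not\equiv0$. Near a zero of $\mathcal D$, the right-hand side is $\mathcal D$ times a continuous nonvanishing function. By Lemma~\ref{lem:sturm}, the zeros of $\mathcal D$ are isolated and have positive index. The indices add up to one, so there is exactly one zero. Since $\mathcal D(0)=0$, this proves \eqref{eq:separation}.

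\smallskip
\emph{Step 3. A degree argument in $w'$.} Fix $w\in\Hp$ and a closed disc $K\subset\Hp$ centered at $w$. For $t=(t_1,0)$, formula \eqref{eq:delta} gives
\[
\delta_1(w',t)-\delta_2(w,t)=t_1(w'-w)+o(t_1)
\]
uniformly for $w'\in K$. For all large $t_1$, this continuous function of $w'$ has winding number one on $\p K$, and hence has a zero in $K$. By \eqref{eq:separation}, the zero is $w'=w$. Therefore $y_1(w,(t_1,0))=y_2(w,(t_1,0))$ for all large $t_1$, and by analyticity for all $t_1\in\R$.

\smallskip
\emph{Step 4. Conclusion.} For the two choices of $e$, the numbers $y_j(w,t)$ are the two coordinates of $U_j(w,t)$ in the real basis $U_j(w,0),\dot U_j(w,0)$. Let $A_0(w)$ be the real-linear map that takes this basis for $j=1$ to the basis for $j=2$. It is continuous in $w$, and Step 3 gives
\[
U_2(w,(t_1,0))=A_0(w)\,U_1(w,(t_1,0)).
\]
Differentiate $n$ times at $t_1=0$. The symmetric solution $\p_{t_1}^n\Psi_j(\cdot,0)$ equals $Q_n+O(1/\zeta)$, where $Q_n$ is a real monic polynomial of degree $n$. By Lemma~\ref{lem:data}, $Q_n$ is independent of $j$. By \eqref{eq:guP} and Lemma~\ref{lem:factor} applied to the difference, this solution is $g[v_{j,P}]$ with $P'=Q_n$. The polynomials $Q_n$ span all real polynomials. Hence
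\[
g[v_{2,P}]\circ X_2^{-1}=A_0\,\big(g[v_{1,P}]\circ X_1^{-1}\big)\quad\text{in }\Hp
\]
for every $P$. The first identity in \eqref{eq:chain} converts this into \eqref{eq:gauge}. The last assertion follows from Lemma~\ref{lem:data}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Multiplication by positive functions reduces the theorem to the case $a_j=a_{\mu_j}$. We show that $\mu_1=\mu_2$, starting from \eqref{eq:gauge}.

\smallskip
\emph{Step 1. The matrix factor is the identity.} Let $\xi\in\R^2$, and let $B\Subset D$ be a disc. The linear function $\xi\cdot x$ solves the first equation. By Lemma~\ref{lem:runge}, there are $P_n$ with $v_{1,P_n}\to\xi\cdot x$ in $W^{2,2}(B)$. For a solution $v$ of either equation, the complex conjugate $2\p v$ of $\nabla v$ is $k$-quasiregular. Thus $\nabla v_{1,P_n}\to\xi$ locally uniformly in $B$, by \ref{Q2}. By \eqref{eq:gauge},
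\[
\nabla v_{2,P_n}\to(A\xi)\circ\Phi^{-1}\quad\text{locally uniformly in }\Phi(B).
\]
Hence the conjugate of $(A\xi)\circ\Phi^{-1}$ is $k$-quasiregular in $\Phi(B)$, and therefore in $D$. It is constant on $\{|\rho|>R\}$. By \ref{Q1}, $A\xi=\xi$ throughout $D$. Thus $A=I$.

\smallskip
\emph{Step 2. The quasiconformal map is the identity.} We now have $\nabla v_{1,P}=(\nabla v_{2,P})\circ\Phi$. By \ref{Q2} we may differentiate almost everywhere, and
\[
D^2v_{1,P}\,(D\Phi)^{-1}=(D^2v_{2,P})\circ\Phi .
\]
The right-hand side is symmetric, so $\tr\big(D^2v_{1,P}\,(D\Phi)^{-1}J\big)=0$ for every $P$. By Corollary~\ref{cor:span}, the symmetric part of $(D\Phi)^{-1}J$ is a multiple of $a_1$. Its antisymmetric part is a multiple of $J$. Thus, for a.e.\ $x$, the matrix $(D\Phi(x))^{-1}$ belongs to
\[
\mathbb A_x=\{\sigma I+\tau\,a_1(x)J:\sigma,\tau\in\R\}.
\]
Since $(a_1J)^2=-(\det a_1)I$, the algebra $\mathbb A_x$ is a field. It therefore contains $D\Phi(x)-I$. On $\mathbb A_x$ we have
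\[
\det(\sigma I+\tau a_1J)=\sigma^2+\tau^2\det a_1\geq C^{-1}|\sigma I+\tau a_1J|^2,
\]
with $C$ depending only on $k$. Hence $\Phi-\mathrm{Id}$ is quasiregular in $D$. It vanishes on an open set, so $\Phi=\mathrm{Id}$.

\smallskip
\emph{Step 3. Conclusion.} We have shown that $\nabla v_{1,P}=\nabla v_{2,P}$. Thus $a_2:D^2v_{1,P}=0$ for all $P$, and Corollary~\ref{cor:span} shows that $a_2$ is a multiple of $a_1$. Both have trace two, so $\mu_1=\mu_2$.
\end{proof}

\section{Unique determination of the nonlinear equation and the source}\label{sec:nonlinear}

\subsection{Linearization at almost every boundary value}

Let $Y$ be the closure of $C_c^\infty(\Gamma)$ in $C^N(\p\Omega)$. It is a separable Banach space, continuously embedded in $H^{3/2}(\p\Omega)$. Let $\mathcal B$ be its open ball of radius $\delta$. By \eqref{eq:apriori}, an elliptic family extends to a Lipschitz map $S:\mathcal B\to W^{2,2}(\Omega)$. The boundary condition and \eqref{eq:cone} remain valid for the extension.

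We use the following version of Rademacher's theorem \cite{Phe}. A Lipschitz map from an open subset of a separable Banach space to a Hilbert space is G\^ateaux differentiable outside a Borel set $\mathcal N$ that is null for every nondegenerate Gaussian measure. The derivative is a bounded linear operator, and the difference quotients converge in norm.

A nondegenerate Gaussian measure has full support, and its translates are again nondegenerate Gaussian measures. Thus the complement of $\mathcal N$ is dense. By Fubini's theorem, for each direction $\phi\in Y$,
\begin{equation}\label{eq:fubini}
\{\sigma\in\R:\varphi+\sigma\phi\in\mathcal N\}\text{ is Lebesgue null for a dense set of }\varphi\in Y.
\end{equation}

The next lemma produces a linearized equation without differentiating $F$.

\begin{lemma}\label{lem:linearization}
Suppose that an elliptic family $S$ is G\^ateaux differentiable at $\varphi\in\mathcal B$. There is a measurable $\mu$ with $|\mu|\leq k$ such that, for every $\phi\in Y$, the function $v=DS(\varphi)\phi$ solves $L_\mu v=0$ in $\Omega$ and $v|_{\p\Omega}=\phi$.
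\end{lemma}

\begin{proof}
The difference quotients have trace $\phi$ and satisfy \eqref{eq:cone}. Both properties pass to the limit in $W^{2,2}$. Choose a dense sequence $(\phi_n)$ in $Y$, and put $v_n=DS(\varphi)\phi_n$. Since $DS(\varphi)$ is linear, outside one null set we have
\[
\Big|\sum_nr_n\,\p\op v_n(x)\Big|\leq k\Big|\sum_nr_n\,\p^2v_n(x)\Big|
\]
for all finitely supported rational sequences $(r_n)$. By continuity this also holds for real sequences. Hence $\p^2v_n(x)\mapsto\p\op v_n(x)$ defines a real-linear functional of norm at most $k$ on the real span $V_x\subset\C$ of the numbers $\p^2v_n(x)$. Extend it by zero on $V_x^\perp$, and write it as $w\mapsto\re(\mu(x)w)$.

The domain splits into countably many measurable sets, on each of which a fixed selection of at most two of the $\p^2v_n(x)$ is a basis of $V_x$. Thus $\mu$ is measurable. We have $L_\mu v_n=0$ for all $n$, and density gives the assertion for all $\phi$.
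\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The equality of the normal derivatives on $\Gamma$ extends to $\mathcal B$. Let $\mathcal N$ be the exceptional set for the map $(S_1,S_2)$, and let $\varphi\in\mathcal B\setminus\mathcal N$. Lemma~\ref{lem:linearization} gives operators $L_{\mu_1}$ and $L_{\mu_2}$. The normal trace is continuous on $W^{2,2}(\Omega)$, so differentiation shows that they have the same local DN map. By Theorem~\ref{thm:linear}, $\mu_1=\mu_2$. Uniqueness for the Dirichlet problem gives $DS_1(\varphi)=DS_2(\varphi)$.

Fix $\phi\in Y$. Suppose that $\varphi$ is as in \eqref{eq:fubini} and that $\varphi,\varphi+\phi\in\mathcal B$. The Lipschitz curve $\sigma\mapsto(S_2-S_1)(\varphi+\sigma\phi)$, $0\leq\sigma\leq1$, has zero derivative a.e. Hence $(S_2-S_1)(\varphi+\phi)=(S_2-S_1)(\varphi)$. By density and continuity, this holds whenever $\varphi,\varphi+\phi\in\mathcal B$. Thus $S_2-S_1$ is constant.
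\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Sufficiency was explained in Remark~\ref{rem:gauge}. Assume that the local DN maps agree. Let $H_j$ be the structure function of $F_j$, and let $S_j$ be the solution map of \eqref{eq:dirichlet}.

By \eqref{eq:structure}, $S_1$ and $S_2$ are elliptic families, with $\varphi_0=0$ and $\delta=\infty$. Theorem~\ref{thm:local} gives
\[
S_2(\varphi)=S_1(\varphi)+\psi\quad\text{for all }\varphi\in C_c^\infty(\Gamma),\qquad \psi=S_2(0)-S_1(0).
\]
This function satisfies \eqref{eq:psi}. By continuity, the identity holds on the closure of $C_c^\infty(\Gamma)$ in $H^{3/2}(\p\Omega)$.

Define the structure function
\[
\widetilde H(x,w)=H_2(x,w+\p^2\psi(x))-\p\op\psi(x)\quad\text{for }x\in\Omega,
\]
and extend it by zero to $D$. Let $u_P$ be the solutions \eqref{eq:uP} for $H_1$. By \eqref{eq:trace}, $u_P+\psi$ solves the second equation in $\Omega$. Thus $\p\op u_P=\widetilde H(x,\p^2u_P)$ a.e.\ in $D$. Proposition~\ref{prop:family} gives
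\begin{equation}\label{eq:Hconclusion}
H_2(x,w+\p^2\psi(x))=H_1(x,w)+\p\op\psi(x)\quad\text{for a.e.\ }x\in\Omega\text{ and all }w\in\C.
\end{equation}
The zero set of $F_j(x,\cdot)$ is the graph of $H_j(x,\cdot)$, so this is \eqref{eq:conclusion}. Finally, if $F_j(\cdot,0)=0$ for both $j$, then $S_j(0)=0$ and $\psi=0$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:source}}

\begin{proof}[Proof of Corollary \ref{cor:source}]
In both cases we will have $S_2=S_1+\psi$ with $\psi$ as in \eqref{eq:psi}. It suffices to show that $D^2\psi$ is a.e.\ a multiple of the identity. Indeed, $\psi_{11}=\psi_{22}$ and $\psi_{12}=0$ imply that all third derivatives vanish. Thus $\psi$ is the sum of $c|x|^2$ and an affine function. It vanishes with its gradient on an arc, so $\psi=0$. The two equations then have a common solution, and $f_1=f_2$.

In case (i), apply Theorem~\ref{thm:main} to $F_j(x,M)=G(M)-f_j(x)$. Invariance of $G$ implies that $H_j(x,w)$ depends on $w$ only through $|w|$. By \eqref{eq:Hconclusion}, $H_1(x,\cdot)$ is invariant under rotations about $0$ and under rotations about $-\p^2\psi(x)$. Rotations about two distinct points generate a group that acts transitively on $\C$. If $\p^2\psi(x)\neq0$, then $H_1(x,\cdot)$ would be constant, and $\{G=f_1(x)\}$ would be a plane. Hence $\p^2\psi=0$ a.e., as required.

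In case (ii), the convex hull of the compact set of Hessians is a compact subset of $\mathcal O$. Integration of $DG$ along segments shows that $S_1,S_2$ are elliptic families. By Theorem~\ref{thm:local}, $S_2=S_1+\psi$ on $\mathcal B$. The extended maps still give solutions, with Hessians in the same compact set.

Let $\varphi$ be a point of differentiability of $S_1$. Put $M_j=D^2S_j(\varphi)$ and $a_j=DG(M_j)$. For $\phi\in Y$, the Hessians of the difference quotients converge a.e.\ along a sequence. Hence $v=DS_1(\varphi)\phi$ satisfies $a_j:D^2v=0$ for both $j$. By Theorem~\ref{thm:linear}, $a_1$ and $a_2$ are proportional a.e.

Invariance of $G$ implies that $a_j$ commutes with $M_j$. If $M_1(x)$ is not a multiple of the identity, neither is $a_1(x)$, and both $M_1(x)$ and $M_2(x)$ are diagonal in its eigenbasis. Thus $M_1$ commutes with $M_2$, and with $D^2\psi=M_2-M_1$, almost everywhere. Put
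\[
b=(D^2\psi)J-J(D^2\psi).
\]
This matrix is bounded, symmetric and trace free, and it does not depend on $\varphi$. The commutation relation gives $b:D^2S_1(\varphi)=0$. This holds for a dense set of $\varphi$, and hence for all $\varphi\in\mathcal B$.

Differentiate at one point of differentiability. Then $b:D^2v=0$ for every solution of $a_1:D^2v=0$ with boundary value in $C_c^\infty(\Gamma)$. Extend $b$ by zero to $D$. By \eqref{eq:trace} and Corollary~\ref{cor:span}, $b$ is a multiple of $a_1$. Since $b$ is trace free, $b=0$. Thus $D^2\psi$ commutes with $J$, and is a multiple of the identity.
\end{proof}

\end{document}
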